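\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{que}[prop]{Question}
\newtheorem{expl}[prop]{Example}
\newtheorem{rem}[prop]{\it Remark}
\newtheorem{say}[prop]{}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ko}{\mathit{ko}}
\newcommand{\ku}{\mathit{ku}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spin}{Spin}

\title{Finite $p$-groups acting on Calabi--Yau varieties and spin manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Moraga's conjecture on the rank of abelian $2$-groups acting on Calabi--Yau varieties in dimensions $n\equiv 1 \bmod 4$. The conjecture fails for every odd prime. We correct the bound, and prove it for all $p$-groups that do not preserve the volume form. The main step shows that large orbits force the bordism class of a manifold to have high Adams filtration.
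\end{abstract}

\maketitle

\section{Introduction}

A {\it Calabi--Yau variety} is a smooth, complex, projective variety $X$ of dimension $n\geq 1$ such that $K_X$ is trivial and $H^i(X,\cO_X)=0$ for $0<i<n$. We call a generator of $H^0(X,K_X)$ the {\it volume form}. The {\it rank} of a finite group is the least size of a generating set.

Koll\'ar and Zhuang proved that if a finite abelian $p$-group $G$ acts faithfully on a smooth, projective $n$-fold $X$, then
\begin{equation}\label{eq:KZ}
\rank (G)\leq \nu_p\bigl(\chi(X,\cO_X)\bigr)+\tfrac{p}{p-1}n,
\end{equation}
where $\nu_p$ is the $p$-adic valuation \cite[Corollary 9]{KZ}. For a Calabi--Yau variety of even dimension this reads
\begin{equation}\label{eq:Mor}
\rank(G)\leq 2n+1 \quad\text{if } p=2,\qquad
\rank(G)\leq \tfrac{p}{p-1}n \quad\text{if $p$ is odd}.
\end{equation}
In odd dimensions $\chi(X,\cO_X)=0$, so (\ref{eq:KZ}) is vacuous. A conjecture of Moraga, stated in \cite[Remark 22]{KZ}, predicts that (\ref{eq:Mor}) is still true. We confirm it for $p=2$ in half of the odd dimensions.

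\begin{thm}\label{thm:CY2}
Let $G$ be a finite abelian $2$-group acting faithfully on a Calabi--Yau variety of dimension $n\not\equiv 3\bmod 4$. Then $\rank(G)\leq 2n+1$. If $G$ preserves the volume form, then $\rank (G)\leq 2n$. Both bounds are attained for every such $n$.
\end{thm}

The new case is $n\equiv 1\bmod 4$. For every odd $p$ the conjecture is false when $p-1$ divides $n+1$; the Fermat quintic threefold is already a counterexample (Example~\ref{ex:Fermat}). The next result gives the correct bound for groups that move the volume form. They need not be abelian.

\begin{thm}\label{thm:CYp}
Let $G$ be a finite $p$-group acting faithfully on a Calabi--Yau variety of odd dimension $n$. If $G$ does not preserve the volume form, then
\[
\rank(G)\leq n+\bigl\lfloor\tfrac{n+1}{p-1}\bigr\rfloor .
\]
The bound is attained whenever $p-1$ divides $n+1$.
\end{thm}

These results fall short of a complete solution. We obtain no bound for volume preserving actions when $p=2$ and $n\equiv 3\bmod 4$, or when $p$ and $n$ are both odd; see Question~\ref{que}.

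In the proof of Theorem~\ref{thm:CY2} the role of $\chi(X,\cO_X)$ is taken over by the $\alpha$-invariant, the real index of the Dirac operator. For a closed spin manifold $M$ of dimension $m$, it lies in $\pi_m\ko$. This group is $\bZ$ for $m\equiv 0,4\bmod 8$, it is $\bZ/2$ for $m\equiv 1,2\bmod 8$, and it is trivial otherwise. We set $\nu_2=0$ on the nonzero element of $\bZ/2$. The method applies to all smooth actions that lift to the spin structure.

\begin{thm}\label{thm:spin}
Let $M$ be a closed, connected spin manifold of dimension $m$ with $\alpha(M)\neq 0$. Assume that $(\bZ/2)^r$ acts smoothly and faithfully on $M$, and that the action lifts to an action on the spin structure. Then
\[
r\leq m+\nu_2\bigl(\alpha(M)\bigr).
\]
In particular, $r\leq m$ if $m\equiv 1,2\bmod 8$.
\end{thm}

The proof of (\ref{eq:KZ}) rests on the fact that the size of the smallest orbit divides all Chern numbers. Arguments with characteristic numbers go back to Conner and Floyd \cite{CF}; see \cite{Bro, Hau19}, and \cite{Get, Hau26} for recent work on non-abelian groups. They cannot be used here, since the $\alpha$-invariant that we need is a torsion class. Our main technical result replaces divisibility by the Adams filtration, whose definition is recalled in Paragraph~\ref{say:AF}.

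\begin{thm}\label{thm:AF}
Let $G=(\bZ/p)^r$ act smoothly on a closed manifold $M$ of dimension $m$, and let $\pi\colon EG\times_G M\to BG$ be the associated fiber bundle. Let $E$ be a ring spectrum, and assume that the relative tangent bundle of $\pi$ is $E$-oriented.

If every orbit has at least $p^c$ points, then the Gysin image $\pi_!(1)\in E^{-m}(BG)$ has mod $p$ Adams filtration at least $c$. In particular, so does the class $[M]\in\pi_mE$.
\end{thm}

For free actions, the last assertion is the familiar fact that an iterated transfer raises the Adams filtration; see \cite{Sin}, and \cite{Kna} for tori. In general there is no transfer, since the stabilizers vary from point to point.

In Section~\ref{sec:AF} we get around this by enlarging the allowed stabilizers one rank at a time. Each of the $c$ steps induces the zero map on mod $p$ equivariant homology, and so moves the fundamental class one stage up the Adams tower. Theorem~\ref{thm:spin} is proved in Section~\ref{sec:spin}, and Theorems~\ref{thm:CY2} and~\ref{thm:CYp} in Section~\ref{sec:CY}. Section~\ref{sec:other} contains two further consequences.

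\section{Orbits and the Adams filtration}\label{sec:AF}

In this section $G=(\bZ/p)^r$, and $H$ denotes the Eilenberg--Mac\,Lane spectrum of $\bF_p$. A {\it $G$-complex} is a $G$-CW complex.

\begin{say}[Adams filtration]\label{say:AF}
Let $\bar H$ be the fiber of the unit map from the sphere spectrum to $H$. For a spectrum $E$ set $E_s:=\bar H^{\wedge s}\wedge E$. Thus $E_0=E$, and there are fiber sequences
\begin{equation}\label{eq:tower}
E_{s+1}\to E_s\to H\wedge E_s.
\end{equation}
For a space $B$, a class in $E^*(B)$ has {\it Adams filtration} at least $s$ if it is in the image of $E_s^*(B)$. This condition is preserved by pull-back. Taking $B$ to be a point gives the usual filtration of $\pi_*E$; see \cite[Chapter 2]{Rav}.
\end{say}

\begin{say}[Equivariant homology]\label{say:hom}
Let $E$ be a spectrum, with the trivial $G$-action. For a finite $G$-complex $Y$ set
\[
E^G_i(Y):=\pi_i\bigl((E\wedge Y_+)^{hG}\bigr),
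\]
where $(\ )^{hG}$ denotes homotopy fixed points. For an arbitrary $G$-complex we take the direct limit over the finite subcomplexes. This is an equivariant homology theory in $Y$, and a fiber sequence in the variable $E$ gives a long exact sequence. We write $\tilde E^G_*$ for the reduced theory on pointed $G$-complexes. We use three standard properties.

\begin{enumerate}
\item[(a)] For a subgroup $K\leq G$ we have $E^G_i(G/K)=E^{-i}(BK)$. The groups $H^G_*(Y)$ are modules over $H^*(BG)$, which acts on $H^G_*(G/K)$ through restriction to $BK$.

\item[(b)] Let $W$ be a complex representation of $G$, with one point compactification $S^W$. The Thom isomorphism identifies the map $\tilde H^G_*(Y)\to \tilde H^G_*(S^W\wedge Y)$ induced by $S^0\subset S^W$ with multiplication by the top Chern class of $W$.

\item[(c)] A closed, smooth $G$-manifold $M$ is a finite $G$-complex \cite{Ill}. In the situation of Theorem~\ref{thm:AF}, equivariant Atiyah duality \cite[III.5]{LMS} and the Thom isomorphism give
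$E^G_{m}(M)\cong E^0(EG\times_GM)$.
Under this identification, $E^G_m(M)\to E^G_m(\mathrm{pt})=E^{-m}(BG)$ is the Gysin map $\pi_!$.
\end{enumerate}
\end{say}

For $0\leq j\leq r$, let $U_j$ be the universal space for the family of subgroups of index at least $p^j$. This is a $G$-complex whose fixed set $U_j^K$ is contractible if $[G:K]\geq p^j$, and empty otherwise. If all orbits of a $G$-complex have at least $p^j$ points, then it has a $G$-map to $U_j$, unique up to $G$-homotopy. In particular, there are maps $U_{j+1}\to U_j$. Note that $U_0$ is $G$-homotopy equivalent to a point.

The following is a homological form of the Atiyah--Bredon sequence \cite{Bre} of a point. It is close in spirit to Stong's exact sequences for unoriented $(\bZ/2)^r$-bordism \cite{Sto70}. The idea of studying such universal spaces through local cohomology is due to Greenlees \cite{Gre}.

\begin{prop}\label{prop:zero}
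The map $H^G_*(U_{j+1})\to H^G_*(U_j)$ is zero for $0\leq j<r$.
\end{prop}

\begin{proof}
Let $S\subset H^*(BG)$ be the subring generated by the mod $p$ Chern classes $c_1(\lambda)$ of the characters $\lambda\colon G\to\bC^*$. It is a polynomial ring in $r$ variables, and $H^*(BG)$ is a finite, free $S$-module. We view $N_j:=H^G_*(U_j)$ as an $S$-module and disregard the grading.

For a subgroup $K$, the kernel of $S\to H^*(BK)$ is generated by the $c_1(\lambda)$ with $\lambda|_K=1$. It is a prime ideal of height $\log_p[G:K]$. For $1\leq i\leq r$, let $\fa_i$ be the intersection of these kernels over all $K$ of index at least $p^i$. Then $\fa_i$ has height $i$. Since $N_0=H^*(BG)$ is free over $S$, its local cohomology satisfies
\begin{equation}\label{eq:depth}
H^k_{\fa_i}(N_0)=0\quad\text{for } k<i.
\end{equation}
On the other hand, every element of $N_i$ is killed by a power of $\fa_i$. This follows from (\ref{say:hom}.a), by induction on the number of cells in a finite subcomplex of $U_i$.

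Let $C_j$ be the cofiber of $(U_{j+1})_+\to (U_j)_+$ and set $A_j:=\tilde H^G_*(C_j)$. We claim that
\begin{equation}\label{eq:acyclic}
H^k_{\fa_i}(A_j)=0\quad\text{for all $k$ and all } i>j.
\end{equation}
To see this, let $T$ be the cofiber of $(U_{j+1})_+\to S^0$. For a subgroup $L$, the fixed set $T^L$ is $S^0$ if $[G:L]\leq p^j$, and is contractible otherwise. Since $U_j\times U_{j+1}\simeq U_{j+1}$, we have $C_j\simeq (U_j)_+\wedge T$. For each subgroup $K$ of index exactly $p^j$ set
\[
D_K:=E(G/K)_+\wedge T,
\]
where $E(G/K)$ is a free, contractible $G/K$-complex. Its $L$-fixed set $E(G/K)^L$ is contractible if $L\leq K$, and empty otherwise. Therefore $D_K^K\simeq S^0$, and $D_K^L$ is contractible for all $L\neq K$. The maps $E(G/K)\to U_j$ induce
\[
\textstyle\bigvee_{[G:K]=p^j} D_K\to (U_j)_+\wedge T\simeq C_j.
\]
This is a homotopy equivalence on every fixed set, hence a $G$-homotopy equivalence. So $A_j$ is the direct sum of the modules $\tilde H^G_*(D_K)$.

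Let $W_K$ be the sum of all characters of $G$ that are nontrivial on $K$. It has no nonzero $K$-fixed vector, so $D_K\to S^{W_K}\wedge D_K$ is also a homotopy equivalence on every fixed set. By (\ref{say:hom}.b), the element
\[
e_K:=\textstyle\prod_{\lambda|_K\neq 1}c_1(\lambda)\in S
\]
acts invertibly on $\tilde H^G_*(D_K)$. If $[G:L]>p^j$ then $K\not\subset L$, so some character is trivial on $L$ but not on $K$. Thus $e_K\in\fa_i$ for $i>j$. The local cohomology of a module vanishes if some element of the ideal acts invertibly on it. This proves (\ref{eq:acyclic}).

Now we use induction on $j$. Assume that $N_{k+1}\to N_k$ is zero for all $k<j$. Then there are short exact sequences
\[
0\to N_k\to A_k\to N_{k+1}\to 0\quad\text{for } k<j.
\]
Set $\fa:=\fa_{j+1}$. By (\ref{eq:acyclic}) and (\ref{eq:depth}),
\[
H^0_{\fa}(N_j)\cong H^1_{\fa}(N_{j-1})\cong\cdots\cong H^j_{\fa}(N_0)=0.
\]
So no nonzero element of $N_j$ is killed by a power of $\fa$, whereas every element of $N_{j+1}$ is. Hence $N_{j+1}\to N_j$ is zero.
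\end{proof}

\begin{cor}\label{cor:ghost}
Let $Y$ be a finite $G$-complex whose orbits have at least $p^{j+1}$ points, where $j\geq 0$. Then there is a $G$-map $f\colon Y\to Y'$ to a finite $G$-complex whose orbits have at least $p^j$ points, such that
\[
f_*\colon (H\wedge F)^G_*(Y)\to (H\wedge F)^G_*(Y')
\]
is zero for every spectrum $F$.
\end{cor}

\begin{proof}
We may assume that $Y$ is nonempty, so $j<r$. By Proposition~\ref{prop:zero}, the composite $Y\to U_{j+1}\to U_j$ is zero on $H^G_*$. By (\ref{say:hom}.a), $H^G_*(Y)$ is finitely generated over the noetherian ring $S$. So there is a finite subcomplex $Y'\subset U_j$, containing the image of $Y$, such that $H^G_*(Y)\to H^G_*(Y')$ is already zero.

The spectrum $H\wedge F$ is a wedge of suspensions of $H$, and therefore a retract of a product of suspensions of $H$. For a finite $G$-complex $Z$, the functor $E\mapsto E^G_*(Z)$ commutes with products. Thus $f_*$ is zero on $(H\wedge F)^G_*$ as well.
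\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AF}]
For $0\leq s\leq c$ we construct a finite $G$-complex $Y_s$ whose orbits have at least $p^{c-s}$ points, and a class $y_s\in (E_s)^G_m(Y_s)$ whose image in $E^G_m(\mathrm{pt})$ is $\pi_!(1)$.

By (\ref{say:hom}.c) we can start with $Y_0=M$ and the class $y_0$ corresponding to $1$. For $s<c$, let $f\colon Y_s\to Y_{s+1}$ be given by Corollary~\ref{cor:ghost}. Then $f_*y_s$ maps to zero in $(H\wedge E_s)^G_m(Y_{s+1})$. By (\ref{eq:tower}), it lifts to a class $y_{s+1}\in (E_{s+1})^G_m(Y_{s+1})$.

The image of $y_c$ in $(E_c)^G_m(\mathrm{pt})=E_c^{-m}(BG)$ is a lift of $\pi_!(1)$, as required. The class $[M]$ is the restriction of $\pi_!(1)$ to a point of $BG$.
\end{proof}

In order to get a small orbit from Theorem~\ref{thm:AF}, we need an upper bound for the Adams filtration. For the connective real and complex $K$-theory spectra $\ko$ and $\ku$, the filtration is classical.

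\begin{say}[Connective $K$-theory]\label{say:K}
The following facts can be read off from the Adams spectral sequences computed in \cite[Section 3.1]{Rav}, all of which collapse.

\begin{enumerate}
\item[(a)] Let $p=2$. A nonzero element $a\in\pi_m\ko$ has Adams filtration exactly $\varphi(m)+\nu_2(a)$, where
\[
\begin{array}{c|cccc}
m & 8k & 8k+1 & 8k+2 & 8k+4\\ \hline
\varphi(m) & 4k & 4k+1 & 4k+2 & 4k+3
\end{array}
\]

\item[(b)] Let $p$ be any prime. A nonzero element $a\in\pi_{2k}\ku=\bZ$ has Adams filtration exactly $\lfloor\frac{k}{p-1}\rfloor+\nu_p(a)$. A nonzero element of $\pi_{2k}(\ku/p)=\bZ/p$ has Adams filtration exactly $\lfloor\frac{k}{p-1}\rfloor$.
\end{enumerate}

For the last claim, recall that $\ku/p$ is the wedge of the spectra $\Sigma^{2i}k(1)$ for $0\leq i\leq p-2$, where $k(1)$ is the first connective Morava $K$-theory. The $E_2$-term for $k(1)$ is $\bF_p[v_1]$, with $v_1$ in degree $2p-2$ and filtration $1$.
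\end{say}

\begin{rem}
For a compact complex manifold $X$ of dimension $n$, the class $[X]\in\pi_{2n}\ku$ is $\chi(X,\cO_X)$. So for $E=\ku$, Theorem~\ref{thm:AF} recovers the elementary abelian case of \cite[Proposition 8]{KZ}, and hence (\ref{eq:KZ}). The term $\frac{n}{p-1}$, which came from the denominator of the Todd class, now appears as the Adams filtration of the $n$th power of the Bott element.
\end{rem}

\section{Actions on spin manifolds}\label{sec:spin}

A spin vector bundle is $\ko$-oriented \cite{ABS}, and the resulting class $[M]\in\pi_m\ko$ of a closed spin manifold is $\alpha(M)$; see \cite[II.7]{LM}. When a finite group acts on $M$, we use an invariant metric to form the principal $\Spin(m)$-bundle.

\begin{prop}\label{prop:orbit}
Let $M$ be a closed spin manifold of dimension $m$ with $\alpha(M)\neq 0$. Assume that $G=(\bZ/2)^r$ acts smoothly on $M$, and that the action lifts to an action on the spin structure. Then there is a point $x\in M$ whose stabilizer satisfies
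\[
\log_2[G:G_x]\leq \varphi(m)+\nu_2\bigl(\alpha(M)\bigr).
\]
\end{prop}

\begin{proof}
The lifted action gives a spin structure on the relative tangent bundle of $EG\times_GM\to BG$, extending the spin structure of $M$. Choose $x$ in an orbit of minimal size $2^c$. By Theorem~\ref{thm:AF}, $\alpha(M)$ has Adams filtration at least $c$. Now apply (\ref{say:K}.a).
\end{proof}

The bound for the stabilizers turns out to be complementary.

\begin{lem}\label{lem:code}
Assume that $m\equiv 0,1,2,4\bmod 8$. Let $K\leq \mathrm{SO}(m)$ be an elementary abelian $2$-group whose inclusion lifts to a homomorphism $K\to\Spin(m)$. Then $\rank(K)\leq m-\varphi(m)$.
\end{lem}

\begin{proof}
We may assume that $K$ consists of diagonal matrices, and view it as a linear code in $\bF_2^m$. An element of weight $w$ has lifts $\pm e_{i_1}\cdots e_{i_w}$ in the Clifford algebra. Here $w$ is even, and the square of either lift is $(-1)^{w/2}$. So all weights are divisible by $4$. Such a code is contained in its dual, hence $\rank(K)\leq m/2$. If equality holds then $K$ is a doubly even, self-dual code, and these exist only when $8\mid m$ \cite[Chapter 19]{MS}.

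Thus $\rank(K)\leq 4k$ for $m=8k, 8k+1, 8k+2$, and $\rank(K)\leq 4k+1$ for $m=8k+4$. In each case the bound equals $m-\varphi(m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spin}]
Set $G:=(\bZ/2)^r$ and let $x$ be as in Proposition~\ref{prop:orbit}. Since $M$ is connected, $G_x$ acts faithfully on $T_xM$. Its action on the fiber of the principal $\Spin(m)$-bundle over $x$ lifts this representation to $\Spin(m)$. By Lemma~\ref{lem:code},
\[
r=\rank(G_x)+\log_2[G:G_x]\leq \bigl(m-\varphi(m)\bigr)+\varphi(m)+\nu_2\bigl(\alpha(M)\bigr).\qedhere
\]
\end{proof}

\section{Actions on Calabi--Yau varieties}\label{sec:CY}

We start with the varieties that realize the bounds. They are the Calabi--Yau counterparts of Esser's hypersurfaces in \cite[Example 12]{KZ}.

\begin{expl}\label{ex:Fermat}
Assume that $n+1=s(p-1)$ for an integer $s$, with $n\geq 1$. Choose an $s\times ps$ matrix $(a_{ij})$ whose maximal minors are all nonzero, and set
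\[
X:=\bigl(\textstyle\sum_j a_{1j}x_j^p=\cdots=\sum_j a_{sj}x_j^p=0\bigr)\subset \bP^{ps-1}.
\]
Every point of $X$ has at least $s+1$ nonzero coordinates, so the Jacobian matrix has rank $s$ there. Thus $X$ is a smooth complete intersection of dimension $n$, and it is a Calabi--Yau variety by adjunction.

The diagonal group $\mu_p^{ps}/\mu_p$ acts faithfully on $X$, and its rank is
\[
ps-1=n+\tfrac{n+1}{p-1}>\tfrac{p}{p-1}n.
\]
For odd $p$ this contradicts (\ref{eq:Mor}). In dimension $3$ we get $(\bZ/5)^4$ acting on the Fermat quintic, and $(\bZ/3)^5$ acting on an intersection of two cubics.

The group acts on the volume form through the determinant. For $p=2$ the construction works for every $n$. It gives a group of rank $2n+1$ whose volume preserving subgroup has rank $2n$.
\end{expl}

\begin{say}[The $\alpha$-invariant of a Calabi--Yau variety]\label{say:alpha}
Let $X$ be a Calabi--Yau variety of dimension $n$. The volume form reduces the structure group of $T_X$ to $\mathrm{SU}(n)$, and so defines a spin structure. It corresponds to the square root $\cO_X$ of $K_X$. By \cite{Hit}, the spaces of positive and negative harmonic spinors for a K\"ahler metric are
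\[
\textstyle\bigoplus_i H^{2i}(X,\cO_X)\quad\text{and}\quad \bigoplus_i H^{2i+1}(X,\cO_X).
\]
The analytic description of the $\alpha$-invariant (see \cite{AS} and \cite[II.7]{LM}) now gives
\[
\alpha(X)=
\begin{cases}
\chi(X,\cO_X)=2 & \text{if } n=4k,\\
\sum_i h^{2i}(X,\cO_X)=1 \bmod 2 & \text{if } n=4k+1,\\
\frac12\chi(X,\cO_X)=1 & \text{if } n=4k+2.
\end{cases}
\]
This nonvanishing is well known in the study of scalar curvature; see \cite{Fut}. The corresponding values of $\varphi(2n)$ are $n$, $n+1$ and $n+1$. So in all three cases
\begin{equation}\label{eq:n+1}
\varphi(2n)+\nu_2\bigl(\alpha(X)\bigr)=n+1.
\end{equation}
\end{say}

\begin{proof}[Proof of Theorem \ref{thm:CY2}]
Replacing $G$ by its subgroup of elements of order at most $2$ does not change the rank, so we may assume that $G$ is elementary abelian. The volume preserving subgroup then has index at most $2$. It is thus enough to prove that $\rank(G)\leq 2n$ when $G$ preserves the volume form.

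Choose a $G$-invariant K\"ahler metric on the variety $X$. Then $G$ acts on the principal $\mathrm{SU}(n)$-bundle of $X$, and hence on the spin structure. By Proposition~\ref{prop:orbit} and (\ref{eq:n+1}), there is a point $x\in X$ such that $\log_2[G:G_x]\leq n+1$. The stabilizer $G_x$ embeds into $\mathrm{SL}(T_xX)$. After diagonalizing it, we see that $\rank(G_x)\leq n-1$. Therefore
\[
\rank(G)=\rank(G_x)+\log_2[G:G_x]\leq 2n.
\]
Both bounds are attained by Example~\ref{ex:Fermat}.
\end{proof}

\begin{rem}
For $n\equiv 1\bmod 4$, the proof works for any compact, connected K\"ahler manifold $X$ such that $K_X$ is trivial and $\sum_i h^{2i}(X,\cO_X)$ is odd. Note also that Example~\ref{ex:Fermat} shows that Theorem~\ref{thm:spin} is sharp for every $m\equiv 2,4\bmod 8$.
\end{rem}

For Theorem~\ref{thm:CYp}, the class $[X]\in\pi_{2n}\ku$ is zero. We use instead the full class $\pi_!(1)$ on $BG$.

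\begin{prop}\label{prop:1-chi}
Let $G=(\bZ/p)^r$ act on a smooth, projective variety $Z$ of dimension $n$. Assume that, as virtual representations of $G$,
\[
\textstyle\sum_i(-1)^iH^i(Z,\cO_Z)=1-\lambda
\]
for a nontrivial character $\lambda$. Then there is a point $z\in Z$ such that $\log_p[G:G_z]\leq \lfloor\frac{n+1}{p-1}\rfloor$.
\end{prop}

\begin{proof}
Let $p^c$ be the minimal size of an orbit. The relative tangent bundle of $\pi\colon EG\times_GZ\to BG$ is complex, hence $\ku$-oriented. By Theorem~\ref{thm:AF}, the class $\pi_!(1)\in \ku^{-2n}(BG)$ has Adams filtration at least $c$.

Choose a subgroup $\bZ/p\leq G$ on which $\lambda$ is nontrivial, and let $B=S^1\cup_p e^2$ be the $2$-skeleton of its classifying space. The pull-back $u\in\ku^{-2n}(B)$ of $\pi_!(1)$ also has Adams filtration at least $c$.

By the index theorem for families \cite{AS}, the image of $u$ in periodic $K$-theory $K^{-2n}(B)\cong K^0(B)$ is the index of the family of Dolbeault complexes. By assumption this is $1-[L_\lambda]$, where $L_\lambda$ is the flat line bundle defined by $\lambda$. It has rank $0$, and it is nonzero since $c_1(L_\lambda)\neq 0$ in $H^2(B,\bZ)=\bZ/p$. So $u$ is a nonzero element of the reduced group $\widetilde{\ku}{}^{-2n}(B)$.

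The Spanier--Whitehead dual of $B$ is the mod $p$ Moore spectrum shifted by $-2$. Thus, for any spectrum $E$,
\[
E^{-2n}(B)\cong \pi_{2n}E\oplus\pi_{2n+2}(E/p),
\]
and the second summand is the reduced group. This decomposition is natural in $E$, and $E_s/p=(E/p)_s$. Hence $u$ gives a nonzero element of $\pi_{2n+2}(\ku/p)$ of Adams filtration at least $c$. By (\ref{say:K}.b) we get $c\leq\lfloor\frac{n+1}{p-1}\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CYp}]
Let $X$ be the variety. By assumption and Serre duality, $G$ acts on $H^n(X,\cO_X)$ by a nontrivial character $\lambda$. Let $\Phi\leq G$ be the Frattini subgroup. Then $\bar G:=G/\Phi$ is elementary abelian and has the same rank as $G$. It acts faithfully on $X/\Phi$. Let $Z\to X/\Phi$ be a $\bar G$-equivariant, projective resolution. Quotient singularities are rational, so
\[
H^i(Z,\cO_Z)\cong H^i(X,\cO_X)^{\Phi}
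\]
as representations of $\bar G$.

If $\lambda|_\Phi\neq 1$, then $\chi(Z,\cO_Z)=1$, and (\ref{eq:KZ}) gives $\rank(\bar G)\leq n+\lfloor\frac{n}{p-1}\rfloor$.

If $\lambda|_\Phi=1$, then $\lambda$ is a nontrivial character of $\bar G$. Since $n$ is odd, the action of $\bar G$ on $Z$ satisfies the assumption of Proposition~\ref{prop:1-chi}; let $z$ be the point it provides. The stabilizer $\bar G_z$ acts faithfully on $T_zZ$, so its rank is at most $n$. Hence $\rank(\bar G)\leq n+\lfloor\frac{n+1}{p-1}\rfloor$.

The last assertion follows from Example~\ref{ex:Fermat}.
\end{proof}

In view of these results, Moraga's conjecture should be replaced by the following.

\begin{que}\label{que}
Let $G$ be a finite abelian $p$-group acting faithfully on a Calabi--Yau variety of dimension $n$. Is $\rank(G)\leq n+\frac{n+1}{p-1}$?
\end{que}

By (\ref{eq:Mor}) and Theorems~\ref{thm:CY2} and~\ref{thm:CYp}, the answer is yes, except possibly when $n$ is odd, $G$ preserves the volume form, and either $p$ is odd or $n\equiv 3\bmod 4$. In these cases the indices used above all vanish.

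For threefolds, an argument that uses only the $\mathrm{SU}(3)$-structure cannot succeed. By \cite{FP}, every finite group is the fundamental group of a closed symplectic $6$-manifold with $c_1=0$, and it acts freely on the universal cover.

\section{Further consequences}\label{sec:other}

Actions of symmetric and alternating groups on rationally connected varieties are bounded in \cite{EJM} and \cite[Corollary 20]{KZ}. The argument of the latter now extends to Calabi--Yau varieties of dimension $n\equiv1\bmod 4$.

\begin{cor}
If the alternating group $A_k$ acts faithfully on a Calabi--Yau variety of dimension $n\not\equiv 3\bmod 4$, then $k\leq 4n+3$.
\end{cor}

\begin{proof}
We may assume that $k\geq 5$. Then $A_k$ is perfect, so it preserves the volume form. It contains a product of $\lfloor k/4\rfloor$ Klein four groups. Theorem~\ref{thm:CY2} gives $2\lfloor k/4\rfloor\leq 2n$.
\end{proof}

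The $\alpha$-invariant is known to vanish in the presence of a non-abelian, compact, connected group of symmetries \cite{LY}, or of a circle action of odd type \cite{Ono}. In the first case, Lawson and Yau construct a metric of positive scalar curvature. Theorem~\ref{thm:spin} gives an analogue for finite groups, with no assumption on lifting.

\begin{cor}
Let $M$ be a closed, simply connected manifold of dimension $m\geq 5$, where $4\nmid m$. If $(\bZ/2)^{2m+4}$ acts smoothly and faithfully on $M$, then $M$ has a metric of positive scalar curvature (not necessarily an invariant one).
\end{cor}

\begin{proof}
By \cite{GL, Sto92}, such a metric exists unless $M$ is spin and $\alpha(M)\neq 0$. Assume that this is the case. Then $m\equiv 1,2\bmod 8$.

The orientation preserving subgroup $G$ has rank $r\geq 2m+3$. The spin structure is unique, so every $g\in G$ has two lifts to it, and the lifts form a central extension $\tilde G$ of $G$ by $\bZ/2$. Squaring a lift defines a quadratic form $q\colon G\to\bF_2$, whose polar form is the commutator pairing.

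Let $W\leq G$ be a maximal subspace on which $q$ vanishes. Then $q$ induces an anisotropic form on $W^\perp/W$, so $\dim (W^\perp/W)\leq 2$ by the Chevalley--Warning theorem. Since $\dim W^\perp\geq r-\dim W$, we get $2\dim W\geq r-2\geq 2m+1$. Thus $\dim W\geq m+1$.

The preimage of $W$ in $\tilde G$ has exponent $2$, hence it splits over $W$. So the action of $W$ lifts to an action on the spin structure, which contradicts Theorem~\ref{thm:spin}.
\end{proof}

\end{document}
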